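\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{{\sl Nonexistence of primary maximal tori for nonlinear Schr\"odinger equations in higher dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
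\maketitle

\begin{abstract}
We prove a converse KAM theorem for the nonlinear Schr\"odinger equation
\[
iu_t=-\operatorname{div}(G\nabla u)+T_vu+f(|u|^2)u,\quad x\in\T^d,\quad d\ge2,
\]
where $f$ is any nonconstant real polynomial and $T_v$ is a Fourier multiplier. It applies to every irrational flat torus with $v=0$ or $v_j\to0$, and to the standard torus with almost every bounded multiplier. In both settings, no invariant torus that winds once around each Fourier angle can satisfy Bourgain's two-sided estimate
\[
c_-a_j\le|\widehat u(j)|\le c_+a_j,\quad j\in\Z^d,
\]
for a polynomial, logarithmic or Gevrey decay profile $a$. The constants $c_\pm$, the size of the nonlinearity and the motion on the torus are arbitrary. Moreover, almost every point of the linear torus $|\widehat u(j)|=Aa_j$ eventually violates every such estimate. Thus the maximal tori that KAM theory provides on the circle have no counterpart in these equations. A degree argument shows that such a torus would make all compressions of the propagators of certain one-dimensional linear equations uniformly invertible. We exclude this by two rigidity theorems of Borg type for time-dependent potentials.

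\medskip
\noindent{\bf Keywords:} Maximal invariant tori, converse KAM theory, nonlinear Schr\"odinger equations, irrational tori, Borg's theorem

\smallskip
\noindent{\bf 2020 Mathematics Subject Classification:} 37K55, 35Q55, 37K45, 35B15
\end{abstract}

\section{Introduction}

\textit{Do the maximal KAM tori of the nonlinear Schr\"odinger equation survive the passage from one space dimension to several?} In 2005, Bourgain \cite{Bou05} constructed invariant tori for the nonlinear Schr\"odinger equation (NLS) on the circle along which every Fourier amplitude stays between two fixed multiples of a prescribed sequence. Tori with this property are called maximal \cite{BP26}. On the circle they are now known to exist for most convolution potentials \cite{BCGP24}. In higher dimensions, the only construction known to us is for the standard torus with a suitably chosen potential \cite{CWW21}. The question has remained open for typical potentials, and for the equation without a potential.

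We answer it negatively, for tori in the homotopy class of the linear ones, in two settings: almost every bounded multiplier on the standard torus, and the equation without a multiplier on every irrational flat torus. The obstruction is present for every nonzero coupling constant, and it applies to Bourgain's own Gevrey profile as well as to polynomial decay.

\subsection{Main result}

Let $\T=\R/(2\pi\Z)$ and $d\ge2$, and let $G$ be a real positive definite symmetric $d\times d$ matrix. We study
\begin{equation}\label{eq:nls}
iu_t=-\operatorname{div}(G\nabla u)+T_vu+f(|u|^2)u,\quad x\in\T^d,\quad T_ve^{ij\cdot x}=v_je^{ij\cdot x},
\end{equation}
where $v$ is a bounded real sequence and $f$ is a real polynomial. A linear change of variables brings the NLS on any flat torus to this form. The matrix $G$ is \textit{irrational} if none of its nonzero multiples has rational entries.

We write $F_j$ for the Fourier coefficients of a function $F$, and $q_j$ for those of $u$. Then \eqref{eq:nls} becomes
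\begin{equation}\label{eq:fourier}
i\dot q_j=\lambda_jq_j+N_j,\quad \lambda_j=Gj\cdot j+v_j,\quad N=f(|u|^2)u.
\end{equation}
This system is locally well posed in the algebra $\ell^1(\Z^d)$, and a solution continues as long as it is bounded there.

A \textit{profile} is a sequence
\begin{equation}\label{eq:profile}
a_j=\la j^{-p}e^{-\varphi(|j|)},\quad \la j=1+|j|,\quad p>d,
\end{equation}
with $\varphi:[0,\infty)\to[0,\infty)$ nondecreasing and subadditive. For $0<c_-\le c_+$, the corresponding \textit{tube} is the compact set
\begin{equation}\label{eq:tube}
\mathcal U=\{q\in\ell^1(\Z^d):\ c_-a_j\le|q_j|\le c_+a_j\text{ for all }j\}.
\end{equation}
A point, or the trajectory issuing from it, is \textit{confined} if the solution exists and lies in $\mathcal U$ for all $t\ge0$.

Give $\T^{\Z^d}$ the product topology and the Haar measure. A \textit{primary torus} in $\mathcal U$ is a continuous map $\Phi:\T^{\Z^d}\to\mathcal U$ such that each coordinate $\Phi_j$ is homotopic to $e^{i\theta_j}$ as a map into $\CC\setminus\{0\}$. The basic example is the linear torus
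\[
\Phi^A(\theta)=(Aa_je^{i\theta_j})_{j\in\Z^d},
\]
which is invariant when $f=0$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0<\delta\le1$. There is a set $\mathcal V_\delta\subset[-\delta,\delta]^{\Z^d}$ of full product Lebesgue measure with the following property. Assume that either
\begin{itemize}
\item[\rm(A)] $G$ is irrational and $v_j\to0$ as $|j|\to\infty$, or
\item[\rm(B)] $G$ is the identity and $v\in\mathcal V_\delta$.
\end{itemize}
Then the following hold for every nonconstant real polynomial $f$, every profile $a$ and all $0<c_-\le c_+$.
\begin{itemize}
\item[\rm(i)] For every primary torus $\Phi$ in $\mathcal U$, the set of $\theta$ for which $\Phi(\theta)$ is confined is nowhere dense. In particular, $\mathcal U$ contains no invariant primary torus.
\item[\rm(ii)] For every $A>0$, the set of $\theta$ for which $\Phi^A(\theta)$ is confined has measure zero.
\end{itemize}
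\end{theorem}

Case (A) contains the focusing and defocusing cubic and quintic equations with no external parameters. In case (B), one set of multipliers serves for all $f$, $a$ and $c_\pm$. Applying (ii) to countably many tubes shows that, for almost every $\theta$, the solution starting at $\Phi^A(\theta)$ satisfies
\[
\sup_{0\le t<T_{\max}}\ \sup_{j\in\Z^d}\left|\log\frac{|q_j(t)|}{|q_j(0)|}\right|=+\infty,
\]
however small $A$ may be. Here $T_{\max}$ is the forward lifespan.

The torus in (i) need not be differentiable or Lagrangian, and its flow need not be linear. Every continuous map into $\mathcal U$ with $|\Phi_j-\Phi_j^A|<Aa_j$ for all $j$ is primary. This is the closeness produced by a KAM iteration in the weighted supremum norm. Every continuous graph of the actions over the Fourier angles is primary as well.

\begin{remark}
The sequences
\[
\la j^{-p}\ \ (p>d),\quad e^{-r\log^\gamma\la j}\ \ (\gamma>1),\quad e^{-r|j|^\gamma}\ \ (0<\gamma<1),\quad \la j^{-p}e^{-r|j|}\ \ (p>d),
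\]
with $r>0$, are all comparable to profiles. For the middle two, the functions $r\log^\gamma(1+x)-p\log(1+x)$ and $rx^\gamma-p\log(1+x)$ are increasing and concave for large $x$. Each therefore differs by a bounded amount from a nonnegative increasing concave function, and such a function is subadditive.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} concerns mode-by-mode estimates. It does not exclude tori that are close to a linear torus only in a Sobolev norm, as in \cite{BP26}, tori in other homotopy classes, or exceptional confined trajectories. It asserts no growth of Sobolev norms. On the standard torus it leaves aside a null set of multipliers, which contains the decaying ones, so it is compatible with constructions in which the multiplier is specially chosen.
\end{remark}

\subsection{Background}

Kuksin \cite[Problem~7.1]{Kuk04} asked whether Hamiltonian PDEs have full-dimensional invariant tori with slowly decaying actions. Bourgain \cite{Bou05} obtained such tori for the quintic NLS on the circle with a bounded multiplier, the amplitudes lying between $\frac12e^{-r\sqrt{|j|}}$ and $2e^{-r\sqrt{|j|}}$. Cong, Liu, Shi, and Yuan \cite{CLSY18} treated all Gevrey exponents, Biasco, Massetti, and Procesi \cite{BMP21} recast the construction as a counterterm theorem, and Cong \cite{Con24} reached the decay $e^{-r\log^\gamma|j|}$ with $\gamma>2$. Biasco, Corsi, Gentile, and Procesi \cite{BCGP24} then proved that, for most potentials, a set of small Gevrey data of large measure lies on invariant tori. Without a potential, Bernier and Procesi \cite{BP26} recently constructed Lagrangian tori on the circle. They point out that their tori are not expected to satisfy Bourgain's two-sided estimate, and that tori which do are known only for equations with convolution potentials.

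For $d\ge2$, finite-dimensional tori were constructed by Bourgain \cite{Bou98}, Eliasson and Kuksin \cite{EK10}, and Procesi and Procesi \cite{PP15}, among others. Cong, Wu, and Wu \cite{CWW21}, who attribute the higher-dimensional problem to Bourgain, obtained full-dimensional tori on the standard torus for a suitably chosen multiplier. On non-rectangular flat tori, Bernier and Camps \cite{BC24} showed that the actions of most small solutions of the cubic equation are almost conserved, in a weighted $\ell^1$ sense, for polynomially long times. One might therefore expect a generic metric, or a random multiplier, to be the most favourable setting for maximal tori. Theorem~\ref{thm:main} shows the opposite. In both settings the differences $\lambda_{j+k}-\lambda_j$ accumulate on a continuum as $|j|\to\infty$, and this makes resonances unavoidable.

Nonexistence criteria for invariant tori are classical in finite dimensions; see \cite{MMS89}. For the NLS, the closest earlier result is due to Tong and Li \cite{TL26}, who formulated nonpersistence as the absence of trajectories in a tube of relative actions. For the quintic equation on the circle, they constructed a Diophantine multiplier for which no trajectory keeps all actions within a relative error $3/10$ of a polynomial profile, when the coupling is small. We use the same kind of tube. Their conclusion covers individual trajectories. Ours covers primary tori and almost every phase, and requires no special multiplier, no smallness and no restriction on the width of the tube.

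Several classical ideas enter the proof. Lemma~\ref{lem:para} is a form of Bony's paralinearization \cite{Bon81}. Limits at infinity along lattice directions appear in the work of Eskin, Ralston, and Trubowitz \cite{ERT84} and in the T\"oplitz--Lipschitz property of \cite{EK10}. Proposition~\ref{prop:borg} is a time-dependent relative of Borg's theorem \cite{Bor46} that a periodic potential without spectral gaps is constant. Its proof follows the pattern of the trace identities of Zakharov and Shabat \cite{ZS72}, and of the use of Riccati equations in the upper half-plane by Johnson and Moser \cite{JM82} and Kotani \cite{Kot84}. We prove below all the versions that we need.

\subsection{Proof strategy}

The mechanism is visible for two modes coupled at exact resonance. After a quarter of a period they have exchanged their coordinates. A torus carried along by this motion cannot keep both coordinates nonzero, because its winding numbers would have to be exchanged too. The difficulty is that the actual coupling is produced by an unknown solution, whose time dependence may be chaotic, and that infinitely many modes take part. The argument has three steps.
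\begin{itemize}
\item On a distant lattice line $j+\Z k$, the normalized coordinates obey a linear one-dimensional Schr\"odinger equation. Its potential is a directional average of $V=\partial_u(f(|u|^2)u)$. If the theorem fails, a degree argument lets us prescribe the phase of each coordinate at a time of our choice. Every compression of the linear propagator then has an inverse of norm at most $c_+/c_-$.
\item The lower bound in \eqref{eq:tube} forces certain Fourier coefficients of $V$ to contain a nearly monochromatic oscillation at all times.
\item These two facts are incompatible. Invertibility allows a Riccati equation to be continued to complex values of the detuning. There the oscillation produces a steady absorption, which the boundary values on the real axis cannot support. In case (A) the detuning ranges over $\R$. In case (B) it ranges over a short interval, and the argument is localized.
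\end{itemize}

Section~\ref{sec:limit} derives the linear equations and states which detunings occur. Section~\ref{sec:degree} contains the degree argument, Section~\ref{sec:line} extracts the oscillation, and Section~\ref{sec:rigidity} proves the two rigidity statements. They are combined in Section~\ref{sec:completion}. Two elementary proofs are postponed to Section~\ref{sec:aux}.

\section{Confined trajectories and their high-frequency limits}\label{sec:limit}

We fix $G$, $v$, $f$ and the tube, and put
\[
K=c_+/c_-,\quad n_0=\deg f\ge1.
\]
Polynomials $F$ in $u,\bar u$ are evaluated along trajectories, and $\partial F$, $\bar\partial F$ denote their derivatives in $u$, $\bar u$. The real function
\[
V=\partial N=f(|u|^2)+|u|^2f'(|u|^2)
\]
will be the potential seen by the high modes.

\subsection{Uniform bounds}

For $j,l\in\Z^d$, $k\in\Z^d\setminus\{0\}$ and $m\in\Z\setminus\{0\}$, definition \eqref{eq:profile} gives
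\begin{equation}\label{eq:weights}
a_l\le\frac{a_{j+l}}{a_j}\le\frac1{a_l},\quad \sum_{l\in\Z^d}a_la_{j-l}\le Ca_j,\quad a_{mk}\le2^p|m|^{-p}a_k.
\end{equation}
Hence $|F_j|\le C_Fa_j$ on $\mathcal U$ for every polynomial $F$. Along a confined trajectory, the normalized coordinates satisfy
\begin{equation}\label{eq:Q}
Q_j:=a_j^{-1}e^{i\lambda_jt}q_j,\quad c_-\le|Q_j|\le c_+,\quad |\dot Q_j|=a_j^{-1}|N_j|\le C.
\end{equation}
Since $a$ is summable, the confined trajectories are uniformly equicontinuous maps from $[0,\infty)$ to $\ell^1$. The same is then true of each coefficient $F_l(t)$. By Gronwall's inequality, the $\ell^1$ distance between two confined trajectories grows at most by a factor $e^{Ct}$. The confined points therefore form a closed set on which the flow is continuous.

For a bounded continuous function $h$ on $[0,\infty)$, scalar or vector valued, set
\[
[h]=\sup_{s\ge0,\ 0\le\tau\le1}\left\|\int_s^{s+\tau}h(t)\,dt\right\|.
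\]
Integration by parts gives
\begin{equation}\label{eq:product}
[\chi h]\le(\|\chi\|_\infty+\|\dot\chi\|_\infty)[h].
\end{equation}
If the functions $h_n$ are uniformly bounded and uniformly equicontinuous, then mollification and \eqref{eq:product} show that
\begin{equation}\label{eq:RL}
[e^{i\Omega_nt}h_n]\to0\quad\text{whenever }|\Omega_n|\to\infty.
\end{equation}

\subsection{Removal of the nonresonant terms}

A high Fourier coefficient of a product comes mainly from the terms with a single high factor. The following statement of this fact is proved in Section~\ref{sec:para}.

\begin{lemma}\label{lem:para}
For every polynomial $F$ there are numbers $\epsilon_R$, tending to zero as $R\to\infty$, such that on $\mathcal U$
\[
\Big|F_j-\sum_{|l|\le R}\big((\partial F)_l\,q_{j-l}+(\bar\partial F)_l\,\bar q_{l-j}\big)\Big|\le\epsilon_Ra_j,\quad |j|>2R.
\]
\end{lemma}

Averaging in time leaves only the terms that oscillate near a given frequency. A superscript $n$ denotes evaluation along a trajectory $u^n$.

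\begin{lemma}\label{lem:filter}
Let $u^n$ be confined trajectories, $|j_n|\to\infty$, $\Omega_n\in\R$ and $L\subset\Z^d$. Assume that $|\Omega_n+\lambda_{l-j_n}|\to\infty$ for every $l\in\Z^d$, and that $|\Omega_n-\lambda_{j_n-l}|\to\infty$ for every $l\notin L$. Then, for every $R$,
\[
\limsup_{n\to\infty}\ a_{j_n}^{-1}\Big[e^{i\Omega_nt}\Big(F^n_{j_n}-\sum_{l\in L,\ |l|\le R}(\partial F)^n_l\,q^n_{j_n-l}\Big)\Big]\le\epsilon_R.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:para}, up to an error $\epsilon_R$ we have to estimate finitely many terms
\[
\frac{a_{j_n-l}}{a_{j_n}}e^{i(\Omega_n-\lambda_{j_n-l})t}(\partial F)^n_lQ^n_{j_n-l}\quad(l\notin L),\qquad
\frac{a_{j_n-l}}{a_{j_n}}e^{i(\Omega_n+\lambda_{l-j_n})t}(\bar\partial F)^n_l\bar Q^n_{l-j_n}.
\]
Their seminorms tend to zero by \eqref{eq:weights}, \eqref{eq:Q} and \eqref{eq:RL}.
\end{proof}

\subsection{The linear equation on a distant line}

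Call a sequence $(j_n)$ in $\Z^d$ \textit{free} if $|Gj_n\cdot l|\to\infty$ for every $l\in\Z^d\setminus\{0\}$. Translates and subsequences of free sequences are free. Let $k\in\Z^d$ be primitive. A real sequence $E=(E_m)_{m\in\Z}$ is a \textit{limit spectrum along $k$} if there are $j_n\in\Z^d$ such that
\begin{equation}\label{eq:row}
\lambda_{j_n+mk}-\lambda_{j_n}\to E_m-E_0\quad(m\in\Z),\qquad |Gj_n\cdot l|\to\infty\quad(l\in\Z^d\setminus\Z k).
\end{equation}
As $d\ge2$, this implies $|j_n|\to\infty$. The next proposition, proved in Section~\ref{sec:selection}, contains what we need from hypotheses (A) and (B).

\begin{proposition}\label{prop:rows}
The set $\mathcal V_\delta$ can be chosen so that there is a free sequence $(k_n)$ of primitive vectors with the following property.

In case {\rm(A)}, for each $k=k_n$ and each $\alpha\in\R$, the sequence $(Gk\cdot k)m^2+\alpha m$ is a limit spectrum along $k$.

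In case {\rm(B)}, for each $k=k_n$, $\nu\in\Z$ and $\xi\in[-\delta,\delta]^\Z$, the sequence $|k|^2m^2+2\nu m+\xi_m$ is a limit spectrum along $k$. In addition, $\liminf_n|v_{k_n-l}|=0$ for every $l\in\Z^d$.
\end{proposition}

For each limit spectrum we fix a sequence $(j_n)$ satisfying \eqref{eq:row}. By \eqref{eq:weights} and Fatou's lemma, we may choose it so that
\begin{equation}\label{eq:b}
b_m:=\lim_{n\to\infty}\frac{a_{j_n+mk}}{a_{j_n}}\in(0,\infty),\qquad \sum_{m'\in\Z}a_{(m-m')k}\,b_{m'}\le Cb_m.
\end{equation}

\begin{lemma}\label{lem:limit}
Let $u^n$ and $u$ be confined trajectories with $u^n(0)\to u(0)$, where $n$ runs through an infinite set of integers. Along a subsequence, each function
\[
w^n_m(t)=a_{j_n}^{-1}e^{i(\lambda_{j_n}-E_0)t}q^n_{j_n+mk}(t)
\]
converges locally uniformly on $[0,\infty)$. With $V$ evaluated along $u$, the limit satisfies
\begin{gather}
i\dot w_m=E_mw_m+\sum_{m'\in\Z}V_{(m-m')k}(t)\,w_{m'},\label{eq:linear}\\
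c_-b_m\le|w_m(t)|\le c_+b_m,\quad m\in\Z,\quad t\ge0.\label{eq:lineartube}
\end{gather}
\end{lemma}

\begin{proof}
We have
\[
i\dot w^n_m=(\lambda_{j_n+mk}-\lambda_{j_n}+E_0)w^n_m+a_{j_n}^{-1}e^{i(\lambda_{j_n}-E_0)t}N^n_{j_n+mk}.
\]
For fixed $m$, the functions $w_m^n$ and their derivatives are uniformly bounded. The Arzel\`a--Ascoli theorem and a diagonal argument give the convergence and \eqref{eq:lineartube}. Integrate the equation in time, and apply Lemma~\ref{lem:filter} at the index $j_n+mk$ with $\Omega_n=\lambda_{j_n}-E_0$ and $L=\Z k$. Its hypotheses follow from \eqref{eq:row}. Since $V^n_l\to V_l$ locally uniformly, we may let $n\to\infty$ and then $R\to\infty$. The resulting series converges uniformly by \eqref{eq:b}, and we obtain the integrated form of \eqref{eq:linear}.
\end{proof}

\section{Winding numbers and uniform invertibility}\label{sec:degree}

We show that a failure of Theorem~\ref{thm:main} supplies many solutions of \eqref{eq:linear}--\eqref{eq:lineartube} with the same potential. By duality, this becomes a lower bound for the propagator that no longer involves the weights $b_m$.

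\subsection{The propagator}

Let $D=\diag(E_m)$, and let $U(t)$ be the unitary propagator of \eqref{eq:linear} on $\ell^2(\Z)$, with $U(0)=I$. Write $\ell^1_b$ for the space with norm $\|\psi\|_b=\sum_mb_m|\psi_m|$. Let $\mathfrak S$ be the Banach algebra of matrices $B$ such that $B$ and $B^*$ are bounded on $\ell_b^1$, normed by the larger of the two operator norms. The Schur test gives
\begin{equation}\label{eq:schur}
\|B\|_{\ell^2\to\ell^2}\le\|B\|_{\mathfrak S}.
\end{equation}
This algebra also acts on the sequences with $\sup_m|w_m|/b_m<\infty$.

By \eqref{eq:b}, the matrix $(V_{(m-m')k}(t))$ is bounded in $\mathfrak S$ uniformly in $t$, and conjugation by $e^{itD}$ preserves its norm. The Dyson series, integrated entrywise, shows that $e^{itD}U(t)$ is a locally Lipschitz function with values in $\mathfrak S$. The same iteration gives uniqueness for \eqref{eq:linear} among solutions with $|w_m(t)|\le Cb_m$. These solutions therefore satisfy
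\begin{equation}\label{eq:wU}
w(t)=U(t)w(0),\quad w(0)=U(t)^*w(t).
\end{equation}

\subsection{Prescribing phases at different times}

Call a confined trajectory $u$ \textit{flexible} if the following holds for every primitive $k$ and every limit spectrum along $k$. Given times $t_m\ge0$ and complex numbers $\zeta_m$ of modulus one, there is a solution of \eqref{eq:linear}--\eqref{eq:lineartube} with
\begin{equation}\label{eq:phases}
w_m(t_m)=\zeta_m|w_m(t_m)|,\quad m\in\Z.
\end{equation}

\begin{lemma}\label{lem:flexible}
If {\rm(i)} or {\rm(ii)} in Theorem~\ref{thm:main} fails, there is a flexible trajectory.
\end{lemma}

\begin{proof}
Suppose that (i) fails. The closed set $\mathcal C$ of those $\theta$ for which $\Phi(\theta)$ is confined then has an interior point $\theta^0$. Denote by $q(t;\theta)$ the trajectory of $\Phi(\theta)$, and let $u$ correspond to $\theta^0$. For $M\ge1$, consider the $(2M+1)$-dimensional torus of points that agree with $\theta^0$ except at the indices $j_n+mk$, $|m|\le M$. It shrinks to $\theta^0$ as $n\to\infty$. Choose an increasing sequence $n=n(M)$ along which these tori lie in $\mathcal C$ and shrink to $\theta^0$. On each of them, the maps
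\[
\theta\longmapsto\left(\frac{q_{j_n+mk}(\tau t_m;\theta)}{|q_{j_n+mk}(\tau t_m;\theta)|}\right)_{|m|\le M},\quad 0\le\tau\le1,
\]
form a homotopy, because confined trajectories have no vanishing coordinate. At $\tau=0$ the degree is one, since $\Phi$ is primary. The map at $\tau=1$ is therefore onto, and some $\theta^n$ is sent to $(\zeta_m)_{|m|\le M}$. Lemma~\ref{lem:limit}, applied to the trajectories of $\Phi(\theta^n)$, gives \eqref{eq:phases}.

Suppose that (ii) fails, so that the set $\mathcal C$ associated with $\Phi^A$ has positive measure. By the martingale convergence theorem, there is $\theta^0\in\mathcal C$ such that the measure $\pi_R$ of the section of $\mathcal C$ defined by $\theta_j=\theta_j^0$, $|j|\le R$, tends to one. Let $u$ correspond to $\theta^0$, and fix $\vartheta\in\T^\Z$. Given $M$, choose $R\ge M$ with $1-\pi_R<(\pi M)^{-2M-1}$, and then $n$ so large that $|j_n+mk|>R$ for $|m|\le M$. The section must contain a point whose angles at these indices are within $1/M$ of $\vartheta_m$. Letting $M\to\infty$ in Lemma~\ref{lem:limit}, we find that
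\[
w(t;\vartheta)=U(t)\big(Ab_me^{i\vartheta_m}\big)_{m\in\Z}
\]
satisfies \eqref{eq:lineartube} for every $\vartheta$. Its coordinates are continuous in $(t,\vartheta)$. The same degree argument, now in the variables $\vartheta_m$ with $|m|\le M$, gives \eqref{eq:phases} for these $m$. Compactness of $\T^\Z$ then gives it for all $m$.
\end{proof}

\subsection{Compressions of the propagator}

For $S\subset\Z$, let $U_S(t)=(U_{mm'}(t))_{m,m'\in S}$.

\begin{proposition}\label{prop:invert}
Let $u$ be flexible. For every limit spectrum, every nonempty $S\subset\Z$ and every $t\ge0$, the operator $U_S(t)$ is invertible on $\ell^2(S)$ and
\[
\|U_S(t)^{-1}\|\le K.
\]
\end{proposition}

\begin{proof}
Let $\psi\in\ell_b^1$ be supported in $S$, and write $\la{w,\psi}=\sum_mw_m\bar\psi_m$. Take $t_m=t$ for $m\in S$ and $t_m=0$ otherwise, and choose the phases so that
\[
w_m(t)\bar\psi_m\ge0\quad(m\in S),\qquad w_m(0)\overline{(U(t)^*\psi)_m}\le0\quad(m\notin S).
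\]
Then \eqref{eq:lineartube} and \eqref{eq:wU} give
\[
c_-\|\psi\|_b\le\la{w(t),\psi}=\la{w(0),U(t)^*\psi}\le\Re\la{w(0),U_S(t)^*\psi}\le c_+\|U_S(t)^*\psi\|_b.
\]
Exchanging the two times gives $c_-\|\psi\|_b\le c_+\|U_S(t)\psi\|_b$.

Both bounds hold also for $B(t)=e^{itD}U_S(t)$. Consequently, whenever $B(t)$ is invertible in the algebra $\mathfrak S$ over the index set $S$, its inverse has norm at most $K$. The path $B$ is continuous in this algebra and $B(0)=I$. By the Neumann series, the set of times at which it is invertible is both open and closed, so it is $[0,\infty)$. Now apply \eqref{eq:schur}.
\end{proof}

\section{A persistent oscillation in the potential}\label{sec:line}

Nothing is known about the time dependence of the low modes. A mode far along a free sequence, however, only feels the mean $V_0(t)$ of the potential. In a product of $n_0$ such modes and $n_0$ conjugates, this common phase cancels. We isolate one of these products inside $V$.

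\begin{proposition}\label{prop:line}
Let $u$ be confined, let $\mathcal J$ be a free sequence, and let $\eta>0$. There are $\rho>0$, signs $\sigma_i$ and terms $j^1,\dots,j^{2n_0-1}$ of $\mathcal J$ with the following property. Put
\[
l=\sum_i\sigma_ij^i,\quad \Omega=\sum_i\sigma_i\lambda_{j^i}.
\]
For every $k$ sufficiently far along any given free sequence, there is $\beta\in C^1([0,\infty))$ such that
\begin{equation}\label{eq:line}
\begin{gathered}
\big[e^{i(\lambda_{k-l}+\Omega)t}V_k-\varepsilon\beta\big]\le\eta\varepsilon,\quad\varepsilon=\rho a_{k-l},\\
c_-^{2n_0}\le|\beta|\le c_+^{2n_0},\quad[\dot\beta]\le\eta.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Let $j$ tend to infinity along a free sequence. For a fixed polynomial $F$ and a fixed $l$, apply Lemma~\ref{lem:filter} at the index $j+l$, with frequency $\lambda_j$ and $L=\{l\}$. This gives the first of the relations
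\begin{equation}\label{eq:free}
\big[a_j^{-1}e^{i\lambda_jt}F_{j+l}-(\partial F)_lQ_j\big]\to0,\qquad\big[\dot Q_j+iV_0Q_j\big]\to0.
\end{equation}
The second is its special case $F=N$, $l=0$.

Let $F$ be a polynomial whose homogeneous part of highest degree is a nonzero multiple of $u^r\bar u^{r'}$. We claim that, for every $\eta>0$, there are signed sums $l$ and $\Omega$ as above, with $r+r'$ terms, a number $\rho>0$, and a $C^1$ function $\beta$ with bounded derivative, such that
\begin{equation}\label{eq:induction}
\big[e^{i\Omega t}F_l-\rho\beta\big]\le\eta\rho,\quad c_-^{r+r'}\le|\beta|\le c_+^{r+r'},\quad\big[\dot\beta+i(r-r')V_0\beta\big]\le\eta.
\end{equation}
We argue by induction on $r+r'$. For constant $F$, take $l=0$, $\Omega=0$, $\rho=|F|$ and $\beta=F/|F|$. Since $V_0$ is real, data $(l,\Omega,\rho,\beta)$ for $F$ give data $(-l,-\Omega,\rho,\bar\beta)$ for $\bar F$. In the inductive step we may thus assume $r\ge1$.

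Let $(l,\Omega,\rho,\beta)$ be data for $\partial F$ with accuracy $\eta'$. By \eqref{eq:Q}, \eqref{eq:product} and \eqref{eq:free},
\begin{gather*}
\big[a_j^{-1}e^{i(\lambda_j+\Omega)t}F_{j+l}-\rho\beta Q_j\big]\le C\eta'\rho+o(1),\\
\Big[\frac d{dt}(\beta Q_j)+i(r-r')V_0\beta Q_j\Big]\le C\eta'+o(1),
\end{gather*}
where $C$ depends only on the bounds in \eqref{eq:Q}. Take $\eta'=\eta/(2C)$. Then $(j+l,\lambda_j+\Omega,\rho a_j,\beta Q_j)$ satisfies \eqref{eq:induction} for $F$, for every $j$ sufficiently far along any free sequence. Choosing $j$ in $\mathcal J$ proves the claim.

The leading part of $V$ is a nonzero multiple of $u^{n_0}\bar u^{n_0}$. Apply the claim to $\partial V$, and perform the last step with $j=k-l$. Since now $r=r'$, we obtain \eqref{eq:line}.
\end{proof}

\section{Rigidity for time-dependent linear equations}\label{sec:rigidity}

This section is independent of the nonlinear equation. We show that uniform invertibility cannot hold on a continuum of detunings in the presence of a persistent coupling.

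\subsection{A Borg-type theorem}

Let $\kappa>0$, and let $W_n:[0,\infty)\to\CC$, $n\in\Z$, be uniformly continuous functions such that
\[
W_0=0,\quad W_{-n}=\overline{W_n},\quad g:=\sum_{n\in\Z}|n|\sup_{t\ge0}|W_n(t)|<\infty.
\]
Put $W(t)=(W_{m-m'}(t))_{m,m'\in\Z}$, and let $U^\alpha(t)$ be the propagator of
\[
H=\diag(\kappa m^2+\alpha m)+W(t).
\]
We use block notation for the splitting of $\Z$ into $\{m\ge1\}$, labelled $+$, and $\{m\le0\}$, labelled $-$. The operator norm of $W$ and the sum of the moduli of the entries of $W_{-+}$ are both at most $g$. We write $\la h_T=T^{-1}\int_0^Th\,dt$, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

\begin{proposition}\label{prop:borg}
Suppose that $U_{++}^\alpha(t)$ is invertible and $\|U^\alpha_{++}(t)^{-1}\|\le K$ for all $\alpha\in\R$ and $t\ge0$. Then $\la{|W_n|^2}_T\to0$ as $T\to\infty$, for every $n$.
\end{proposition}

\begin{proof}
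For real $\alpha$, the differentiations below are justified by first factoring out the diagonal flow, which leaves bounded, strongly continuous coefficients.

\textit{Step 1: continuation to the upper half-plane.} We have
\[
i\dot U_{++}=H_{++}U_{++}+W_{+-}U_{-+},\quad i\dot U_{-+}=W_{-+}U_{++}+H_{--}U_{-+}.
\]
Duhamel's formula for the second equation gives $\|U_{-+}(t)\|_{\HS}\le gt$. Hence $\Gamma=U_{-+}U_{++}^{-1}$ satisfies
\begin{equation}\label{eq:Gammabound}
\|\Gamma(t,\alpha)\|\le K,\quad\|\Gamma(t,\alpha)\|_{\HS}\le Kgt.
\end{equation}
It vanishes at $t=0$, and its entries, indexed by $m\le0<m'$, solve the Riccati equation
\begin{equation}\label{eq:riccati}
\begin{gathered}
\dot\Gamma_{mm'}=i\omega_{mm'}\Gamma_{mm'}-i\mathcal N_{mm'},\quad\omega_{mm'}=(m'-m)\big(\alpha+\kappa(m+m')\big),\\
\mathcal N=W_{-+}+W_{--}\Gamma-\Gamma W_{++}-\Gamma W_{+-}\Gamma.
\end{gathered}
\end{equation}
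For $\Im\alpha\ge0$ and $t\ge0$, entrywise multiplication by $e^{i\omega_{mm'}t}$ is a contraction of the Hilbert--Schmidt class. Picard iteration for the Duhamel form of \eqref{eq:riccati} therefore converges in that class, uniformly in such $\alpha$, on a time interval that depends only on $g$ and on a bound for the initial value. It produces a function of $\alpha$ that is bounded and continuous on the closed half-plane and holomorphic inside. The maximum principle for bounded holomorphic functions extends \eqref{eq:Gammabound} to $\Im\alpha\ge0$. The iteration can thus be continued for all $t\ge0$, and \eqref{eq:Gammabound} holds throughout. In particular,
\[
\mu_T(\alpha):=\la{\tr(W_{+-}\Gamma)}_T=\sum_{m\le0<m'}\la{W_{m'-m}\Gamma_{mm'}}_T
\]
is holomorphic in the upper half-plane, continuous up to the boundary, and bounded by $gK$.

\textit{Step 2: large real $\alpha$.} Let $\chi$ be a bounded $C^1$ function with bounded derivative. Integration by parts in \eqref{eq:riccati} gives
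\begin{equation}\label{eq:test}
\omega_{mm'}\la{\chi\Gamma_{mm'}}_T=\la{\chi\mathcal N_{mm'}}_T+i\la{\dot\chi\Gamma_{mm'}}_T-iT^{-1}\chi(T)\Gamma_{mm'}(T).
\end{equation}
Since $\|\mathcal N\|\le g(1+K)^2$, the right-hand side is bounded uniformly in $\alpha$ and $T\ge1$. Thus $\la{\chi\Gamma_{mm'}}_T\to0$ as $\alpha\to+\infty$, uniformly in $T\ge1$. Each $W_n$ is a uniform limit of such functions $\chi$, and the series for $\mu_T$ converges uniformly. Therefore
\begin{equation}\label{eq:largealpha}
\lim_{\alpha\to+\infty}\ \sup_{T\ge1}|\mu_T(\alpha)|=0.
\end{equation}

\textit{Step 3: all real $\alpha$.} By unitarity, $U_{++}^*U_{++}=I-U_{-+}^*U_{-+}$. This operator has a Fredholm determinant, and its derivative is the trace class operator
\[
iU_{-+}^*W_{-+}U_{++}-iU_{++}^*W_{+-}U_{-+}.
\]
It follows that
\[
\frac d{dt}\log\det(U_{++}^*U_{++})=i\tr(\Gamma^*W_{-+})-i\tr(W_{+-}\Gamma)=2\Im\tr(W_{+-}\Gamma).
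\]
The eigenvalues $x$ of $U_{-+}^*U_{-+}$ lie in $[0,1-K^{-2}]$, where $x\le-\log(1-x)\le K^2x$. Consequently,
\begin{equation}\label{eq:trace}
\|U^\alpha_{-+}(T)\|_{\HS}^2\le-2T\Im\mu_T(\alpha)\le K^2\|U^\alpha_{-+}(T)\|_{\HS}^2.
\end{equation}
For an integer $r\ge1$, the shift $m\mapsto m+r$ leaves $W$ unchanged and replaces $\alpha$ by $\alpha+2\kappa r$, up to a scalar added to $H$. The columns of $U^\alpha$ are unit vectors, so
\[
\|U^\alpha_{-+}\|_{\HS}^2\le r+\sum_{m\le r<m'}|U^\alpha_{mm'}|^2=r+\|U^{\alpha+2\kappa r}_{-+}\|_{\HS}^2.
\]
With \eqref{eq:trace}, this gives
\[
0\le-\Im\mu_T(\alpha)\le K^2\Big(\frac r{2T}+|\mu_T(\alpha+2\kappa r)|\Big).
\]
Let $T\to\infty$ and then $r\to\infty$. By \eqref{eq:largealpha}, $\Im\mu_T(\alpha)\to0$ for each real $\alpha$. The Poisson formula and dominated convergence now yield
\begin{equation}\label{eq:muzero}
\Im\mu_T(iy)\to0,\quad y>0.
\end{equation}

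\textit{Step 4: absorption.} Take $\alpha=iy$ with $y=gK+1$, so that $\Im\omega_{mm'}\ge y$. Multiply \eqref{eq:riccati} by $\overline{\Gamma_{mm'}}$, take real parts, integrate and sum. The self-adjoint blocks $W_{--}$ and $W_{++}$ contribute nothing, and the last term of $\mathcal N$ contributes at most $gK\|\Gamma\|_{\HS}^2$. We obtain
\[
\frac{\|\Gamma(T)\|_{\HS}^2}{2T}+(y-gK)\la{\|\Gamma\|_{\HS}^2}_T\le-\Im\mu_T(iy).
\]
By \eqref{eq:muzero}, $\la{\|\Gamma\|_{\HS}^2}_T\to0$. Since $\mathcal N_{mm'}=W_{m-m'}+\mathcal O(\|\Gamma\|)$, identity \eqref{eq:test} shows that $\la{\chi W_{m-m'}}_T\to0$ for every $\chi$ as in Step 2. Approximating $\overline{W_{m-m'}}$ uniformly by such functions finishes the proof.
\end{proof}

\subsection{Detunings in a bounded interval}

In case (B) we can only move a diagonal entry through a short interval. Poles of the Riccati solution may then be created outside this interval and travel towards its centre. We show that, for a coupling of size $\varepsilon$, they need a time of order $\varepsilon^{-2}$ to arrive. A nearly monochromatic coupling produces a contradiction within that time.

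\begin{proposition}\label{prop:local}
For every $K\ge2$ and $0<\delta\le1$ there is $\eta>0$ with the following property. Let $e$ be a unit vector in a complex Hilbert space, $h(t)$ a continuous vector function, $B(t)$ a strongly continuous family of self-adjoint operators, and $\beta$ a scalar $C^1$ function, all defined for $t\ge0$. Assume that, for some $0<\varepsilon\le g$ with $g^2\le\eta\varepsilon$,
\begin{equation}\label{eq:localhyp}
\|h(t)\|,\|B(t)\|\le g,\quad[h-\varepsilon\beta e]\le\eta\varepsilon,\quad K^{-1}\le|\beta|\le K,\quad[\dot\beta]\le\eta.
\end{equation}
Let the scalar $\psi(t,z)$ and the vector $\Psi(t,z)$ solve
\begin{equation}\label{eq:probe}
i\dot\psi=z\psi+\la{\Psi,h},\quad i\dot\Psi=\psi h+B\Psi,\quad\psi(0)=1,\quad\Psi(0)=0.
\end{equation}
Then $|\psi(t,z)|<1/K$ for some $t\ge0$ and some $z\in[-\delta,\delta]$.
\end{proposition}

\begin{proof}
Suppose not. In this proof, constants depend only on $K$ and $\delta$. We take $\eta\le1$ and note that $\varepsilon\le g\le\eta$. The solution is entire in $z$, and we consider $|z|\le2$ with $y=\Im z\ge0$. As long as $\psi\ne0$, put $\Gamma=\Psi/\psi$ and $\Lambda=\log(1+\|\Gamma\|^2)$. Then
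\begin{gather}
\dot\Gamma=iz\Gamma-ih-iB\Gamma+i\la{\Gamma,h}\Gamma,\label{eq:ric2}\\
\dot\Lambda=-2y(1-e^{-\Lambda})+2\Im\la{h,\Gamma}.\label{eq:Lambda}
\end{gather}
The pair $(\psi,\Psi)$ never vanishes, so $\psi$ cannot reach zero while $\Lambda$ stays bounded. For $z\in[-\delta,\delta]$ the flow is unitary, and our assumption reads
\[
\Lambda=-2\log|\psi|\le\Lambda_0:=2\log K.
\]

\textit{Step 1: a region free of zeros.} On a time interval $[s,t]$ where $\Lambda\le\Lambda_0+3$, both $\Gamma$ and $\dot\Gamma$ are bounded by a constant. Since $[h]\le(K+1)\varepsilon$, integration by parts on unit intervals gives
\[
2\left|\int_s^t\la{h,\Gamma}\,dt'\right|\le y_0(1+t-s),\quad y_0:=C_1\varepsilon,
\]
with a constant $C_1\ge1$. Take $\eta$ so small that $y_0\le\delta/4$. Equation \eqref{eq:Lambda} and a continuity argument give two facts.
\begin{itemize}
\item[(a)] If $\Lambda(s)\le\Lambda_0+2$, then $\Lambda\le\Lambda_0+3$ on $[s,s+1/(2y_0)]$.
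\item[(b)] If $y\ge y_0$, then $\Lambda\le\Lambda_0+1$ for all times.
\end{itemize}
In (a), the increase is at most $y_0+1/2<1$. In (b), we have $2(1-e^{-\Lambda})\ge1$ whenever $\Lambda\ge\Lambda_0$, so an excursion above $\Lambda_0$ has height at most $y_0$.

For $0\le n\le n_*:=\lfloor\delta/(2y_0)\rfloor$, set
\[
t_n=\frac n{2y_0},\quad\mathcal R_n=\{z:\ |\Re z|\le\delta-ny_0,\ 0\le y\le y_0\}.
\]
We claim that $\psi\ne0$ on $[0,t_n]\times\mathcal R_n$ and that $\Lambda(t_n,\cdot)\le\Lambda_0+2$ on $\mathcal R_n$. This is clear for $n=0$. If it holds for $n$, then by (a) no zero appears on $\mathcal R_n$ up to time $t_{n+1}$, and $\Lambda(t_{n+1},\cdot)\le\Lambda_0+3$ there. This function is subharmonic, being the logarithm of the squared norm of the holomorphic vector $(1,\Gamma)$. It is at most $\Lambda_0+1$ on the two horizontal sides. Given $x_0$ with $|x_0|\le\delta-(n+1)y_0$, compare it on the rectangle $|\Re z-x_0|\le y_0$, $0\le y\le y_0$, with the harmonic function
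\[
\Lambda_0+1+\frac2{y_0^2}\big((\Re z-x_0)^2+y(y_0-y)\big).
\]
The maximum principle gives $\Lambda(t_{n+1},z)\le\Lambda_0+3/2$ when $\Re z=x_0$, and the claim follows.

Put $T=t_{n_*}$, so that
\begin{equation}\label{eq:T}
C^{-1}\le\varepsilon^2T\le C.
\end{equation}
By the claim and (b), $\psi$ has no zero up to time $T$ on the half-disc $\mathcal D=\{|z|\le\delta/2,\ y\ge0\}$.

\textit{Step 2: a positive harmonic function.} The logarithmic derivative of $e^{izt}\psi$ is $-i\la{\Gamma,h}$. Hence \eqref{eq:Lambda} gives
\begin{equation}\label{eq:Theta}
\Theta(z):=-2\log|e^{izT}\psi(T,z)|=\Lambda(T,z)+2y\int_0^T\frac{\|\Gamma\|^2}{1+\|\Gamma\|^2}\,dt.
\end{equation}
This function is continuous and nonnegative on $\mathcal D$, harmonic inside, and at most $\Lambda_0$ on the diameter. Represent it by harmonic measure. The diameter contributes between $0$ and $\Lambda_0$. By reflection, the Poisson kernel of the arc at the point $iy$, $0<y\le\delta/4$, is a constant multiple of
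\[
\Big(\frac{\delta^2}4-y^2\Big)\Big(\frac1{|\zeta-iy|^2}-\frac1{|\zeta+iy|^2}\Big)\asymp y\Im\zeta,\quad|\zeta|=\frac\delta2.
\]
Therefore
\begin{equation}\label{eq:harnack}
\Theta(iy)\le\Lambda_0+C\,\Theta(i\delta/4),\quad0<y\le\delta/4.
\end{equation}

\textit{Step 3: evaluation on the imaginary axis.} Let $z=iy$ with $0<y\le\delta/4$, and suppose that $\eta/y$ is less than a small constant. From \eqref{eq:ric2},
\[
\frac12\frac d{dt}\|\Gamma\|^2\le-y\|\Gamma\|^2+g\|\Gamma\|(1+\|\Gamma\|^2),
\]
so $\|\Gamma\|\le2g/y<1$ at all times. Duhamel's formula, \eqref{eq:localhyp} and the bound $|\beta(t)-\beta(s)|\le\eta(1+|t-s|)$ then give
\[
\Gamma(t)=-i\int_0^te^{-y(t-s)}h(s)\,ds+\mathcal O\Big(\frac{g^2}{y^2}\Big)
=-i\varepsilon\beta(t)\frac{1-e^{-yt}}y\,e+\mathcal O\Big(\frac{\eta\varepsilon}{y^2}\Big).
\]
Thus $\|\Gamma\|\le C\varepsilon/y$ for all $t$, and $\|\Gamma\|\ge\varepsilon/(Cy)$ for $t\ge1/y$. Also $T\ge2/y$, by \eqref{eq:T} and $\varepsilon\le\eta$. Inserting these bounds in \eqref{eq:Theta} and using \eqref{eq:T}, we find
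\[
\frac1{Cy}\le\Theta(iy)\le\frac Cy.
\]
The upper bound at $\delta/4$ shows that the right-hand side of \eqref{eq:harnack} is bounded by a constant. If we first choose $y$ small, and then $\eta$ small compared with $y$, the lower bound contradicts \eqref{eq:harnack}.
\end{proof}

\section{Completion of the proof}\label{sec:completion}

Assume that Theorem~\ref{thm:main} fails, and let $u$ be the flexible trajectory of Lemma~\ref{lem:flexible}. Let $(k_n)$ be the sequence of Proposition~\ref{prop:rows}. Deleting the real scalar $V_0(t)$ from \eqref{eq:linear} multiplies the propagator by a number of modulus one, which does not affect Proposition~\ref{prop:invert}. We delete it from now on.

\subsection{Irrational tori}

Apply Proposition~\ref{prop:line} with $\mathcal J=(k_n)$ and $\eta=c_-^{2n_0}/4$, and fix $k=k_n$ for which \eqref{eq:line} holds. Then
\begin{equation}\label{eq:lower}
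\int_s^{s+1}|V_k(t)|\,dt\ge\varepsilon\big(|\beta(s)|-2\eta\big)\ge\frac12\varepsilon c_-^{2n_0},\quad s\ge0.
\end{equation}
Put $\kappa=Gk\cdot k$ and $W_m=V_{mk}$ for $m\ne0$. These functions are uniformly continuous, and $\sum_m|m|\sup_t|W_m|<\infty$ by \eqref{eq:weights}, because $p>2$. For every real $\alpha$, the sequence $\kappa m^2+\alpha m$ is a limit spectrum along $k$. Proposition~\ref{prop:invert}, with $S=\{m\ge1\}$, verifies the hypothesis of Proposition~\ref{prop:borg}. Hence $\la{|V_k|^2}_T\to0$, which contradicts \eqref{eq:lower}. This settles case (A).

\subsection{Typical multipliers}

Let $\eta$ be given by Proposition~\ref{prop:local} for $\delta$ and
\[
K_1=\max\{2,K,c_+^{2n_0},c_-^{-2n_0}\}.
\]
Choose for $\mathcal J$ a subsequence of $(k_n)$ on which $|v_j|\le\delta/(2n_0)$. Proposition~\ref{prop:line}, with accuracy $\eta/2$, provides $l$, $\Omega$ and $\rho$, which are now fixed. Let $k$ tend to infinity along a subsequence of $(k_n)$ on which $|v_{k-l}|\le\delta/(2n_0)$. Both subsequences exist by Proposition~\ref{prop:rows}.

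The map $j\mapsto|j|^2$ is additive modulo $2$. Hence $\lambda_{k-l}+\Omega$ lies within $\delta$ of an integer with the parity of $|k|^2$. We can therefore find $\nu\in\Z$ and $\xi\in[-\delta,\delta]$ such that
\[
|k|^2-2\nu+\xi=-(\lambda_{k-l}+\Omega),
\]
and then $\nu=|k|^2+\mathcal O(|k|)$. For every $z\in[-\delta,\delta]$, the sequence
\[
E_0=z,\quad E_{-1}=-(\lambda_{k-l}+\Omega),\quad E_m=|k|^2m^2+2\nu m\quad(m\ne0,-1)
\]
is a limit spectrum along $k$. The functions $\psi=U_{00}$ and $\Psi=(e^{iE_mt}U_{m0})_{m\ne0}$ solve \eqref{eq:probe} in $\ell^2(\Z\setminus\{0\})$, with
\[
h_m=e^{iE_mt}V_{mk},\qquad B_{mm'}=e^{i(E_m-E_{m'})t}V_{(m-m')k}\quad(m\ne m'),\qquad B_{mm}=0.
\]
These coefficients do not depend on $z$. Proposition~\ref{prop:invert} with $S=\{0\}$ gives
\begin{equation}\label{eq:psilower}
|\psi(t,z)|\ge1/K_1,\quad t\ge0,\quad z\in[-\delta,\delta].
\end{equation}

It remains to verify the hypotheses of Proposition~\ref{prop:local}. By \eqref{eq:weights}, $\varepsilon=\rho a_{k-l}\asymp a_k$, and we may take $g=Ca_k\ge\varepsilon$. Thus $g^2\le\eta\varepsilon$ for large $k$. Since $V$ is real, conjugating \eqref{eq:line} gives
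\[
[h_{-1}-\varepsilon\bar\beta]\le\eta\varepsilon/2.
\]
For fixed $m\ne0,-1$ and $l'\in\Z^d$, both
\[
E_m-\lambda_{mk-l'}=2m|k|^2+\mathcal O(|k|),\quad E_m+\lambda_{l'-mk}=2m(m+1)|k|^2+\mathcal O(|k|)
\]
tend to infinity in modulus. Lemma~\ref{lem:filter} with $L=\emptyset$ shows that $[h_m]=o(a_k)$. As $[h_m]\le C|m|^{-p}a_k$ for all $m\ne0$, dominated convergence gives $\sum_{m\ne0,-1}[h_m]=o(a_k)$. Hence \eqref{eq:localhyp} holds for large $k$, with $K_1$ and $\bar\beta$ in place of $K$ and $\beta$, and with $e$ the coordinate vector of index $-1$.

Proposition~\ref{prop:local} now contradicts \eqref{eq:psilower}. This settles case (B). To finish the proof of Theorem~\ref{thm:main}, we only have to establish Lemma~\ref{lem:para} and Proposition~\ref{prop:rows}.

\section{Auxiliary estimates and selection of the lattice lines}\label{sec:aux}

\subsection{Products with one high frequency}\label{sec:para}

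\begin{proof}[Proof of Lemma~\ref{lem:para}]
By linearity, we may take $F=u^{(1)}\cdots u^{(n)}$ with $n\ge1$ and each factor equal to $u$ or $\bar u$. Then
\[
F_j=\sum_{l_1+\dots+l_n=j}u^{(1)}_{l_1}\cdots u^{(n)}_{l_n}.
\]
The expression subtracted in the lemma is the same sum, with each tuple weighted by the number of $i$ such that $|j-l_i|\le R$. Let $|j|>2R$. At least one index has norm greater than $R/n$, and if exactly one does, the weight is one. The error is therefore at most $n$ times the absolute sum over the tuples with two or more such indices.

For every tuple, the properties of $\varphi$ give $\sum_i\varphi(|l_i|)\ge\varphi(|j|)$, and a largest index satisfies $\la{l_i}\ge\la j/n$. This index is determined by the others, one of which still has norm greater than $R/n$. The error is thus bounded by
\[
Ca_j\Big(\sum_{l\in\Z^d}\la l^{-p}\Big)^{n-2}\sum_{|l|>R/n}\la l^{-p}.
\]
Since $p>d$, the last sum tends to zero as $R\to\infty$.
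\end{proof}

\subsection{Directions, detunings and multipliers}\label{sec:selection}

\begin{proof}[Proof of Proposition~\ref{prop:rows}]
We first choose the directions. In case (A), take a $\mathbb Q$-linear map $\varpi:\R\to\mathbb Q$ with $\varpi(G_{11})=1$, and apply it to the entries of $G$ to obtain a nonzero rational matrix $G'$. Let $k\in\Z^d$. If the group $\{Gj\cdot k:j\in\Z^d\}$ is not dense in $\R$, it is cyclic, so $Gk=\tau k'$ with $\tau\in\R$ and $k'\in\Z^d$. Then $G'k=\varpi(\tau)k'$, and hence
\[
G'k\wedge Gk=0.
\]
The quadratic map $x\mapsto G'x\wedge Gx$ is not identically zero. Otherwise every nonzero vector would be an eigenvector of $G^{-1}G'$, and $G'$ would be a multiple of the irrational matrix $G$.

Choose a unit vector $e$, not parallel to a lattice vector, such that $Ge\cdot l\ne0$ for all $l\in\Z^d\setminus\{0\}$ and, in case (A), $G'e\wedge Ge\ne0$. Almost every unit vector qualifies. Take distinct primitive vectors $k_n$ whose directions converge to $e$. This sequence is free. In case (A), after discarding finitely many terms, each group $\{Gj\cdot k_n:j\in\Z^d\}$ is dense.

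Fix one of these vectors $k$. Since $d\ge2$ and $k$ is primitive, there is a unit vector $e'$ with
\[
Ge'\cdot k=0,\quad Ge'\cdot l\ne0\quad(l\in\Z^d\setminus\Z k).
\]
If $j$ is a lattice point nearest to $\tau e'$, then $Gj\cdot k$ is bounded uniformly in $\tau>0$. In case (A), given $\alpha$ and $n$, density allows us to add to $j$ a vector from a finite set, independent of $\tau$, so that $|2Gj\cdot k-\alpha|<1/n$. In case (B), given $\nu$, we can arrange $j\cdot k=\nu$ in the same way, because $k$ is primitive. Taking $\tau$ large compared with the finite set, we obtain distinct points $j_n$ with $|j_n|\to\infty$ and $j_n/|j_n|\to e'$. They satisfy the second condition in \eqref{eq:row}, and
\begin{equation}\label{eq:difference}
\lambda_{j_n+mk}-\lambda_{j_n}=(Gk\cdot k)m^2+2m\,Gj_n\cdot k+v_{j_n+mk}-v_{j_n}.
\end{equation}
In case (A) this converges to $(Gk\cdot k)m^2+\alpha m$, as required.

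In case (B), none of the choices so far depends on $v$. The lines $j_n+\Z k$ are pairwise disjoint, since each contains only one point with $j\cdot k=\nu$. Under the product measure, the sequences $(v_{j_n+mk})_{m\in\Z}$ are therefore independent, and their common law has full support in $[-\delta,\delta]^\Z$. By the Borel--Cantelli lemma, almost surely they visit every member of a countable basis of nonempty open sets infinitely often. Every $\xi\in[-\delta,\delta]^\Z$ is then the limit of a subsequence, along which \eqref{eq:difference} converges to $|k|^2m^2+2\nu m+\xi_m-\xi_0$. Likewise, $\liminf_n|v_{k_n-l}|=0$ almost surely for each $l$. We let $\mathcal V_\delta$ be the intersection of these countably many events, indexed by $k$, $\nu$ and $l$.
\end{proof}

The proof of Theorem~\ref{thm:main} is complete.

\begin{thebibliography}{99}
\small

\bibitem{BC24} J. Bernier, N. Camps, Long time stability for cubic nonlinear Schr\"odinger equations on non-rectangular flat tori, arXiv:2402.04122.

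\bibitem{BP26} J. Bernier, M. Procesi, Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations, arXiv:2610.26044.

\bibitem{BCGP24} L. Biasco, L. Corsi, G. Gentile, M. Procesi, Asymptotically full measure sets of almost-periodic solutions for the NLS equation, arXiv:2412.02648.

\bibitem{BMP21} L. Biasco, J. E. Massetti, M. Procesi, Almost periodic invariant tori for the NLS on the circle, Ann. Inst. H. Poincar\'e C 38 (2021), 711--758.

\bibitem{Bon81} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 209--246.

\bibitem{Bor46} G. Borg, Eine Umkehrung der Sturm--Liouvilleschen Eigenwertaufgabe, Acta Math. 78 (1946), 1--96.

\bibitem{Bou98} J. Bourgain, Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schr\"odinger equations, Ann. of Math. 148 (1998), 363--439.

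\bibitem{Bou05} J. Bourgain, On invariant tori of full dimension for 1D periodic NLS, J. Funct. Anal. 229 (2005), 62--94.

\bibitem{Con24} H. Cong, The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation, Math. Ann. 390 (2024), 671--719.

\bibitem{CLSY18} H. Cong, J. Liu, Y. Shi, X. Yuan, The stability of full dimensional KAM tori for nonlinear Schr\"odinger equation, J. Differential Equations 264 (2018), 4504--4563.

\bibitem{CWW21} H. Cong, X. Wu, Y. Wu, The existence of full dimensional tori for $d$-dimensional nonlinear Schr\"odinger equation, arXiv:2106.13160.

\bibitem{EK10} L. H. Eliasson, S. B. Kuksin, KAM for the nonlinear Schr\"odinger equation, Ann. of Math. 172 (2010), 371--435.

\bibitem{ERT84} G. Eskin, J. Ralston, E. Trubowitz, On isospectral periodic potentials in $\R^n$, Comm. Pure Appl. Math. 37 (1984), 647--676.

\bibitem{JM82} R. Johnson, J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982), 403--438.

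\bibitem{Kot84} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

\bibitem{Kuk04} S. B. Kuksin, Fifteen years of KAM for PDE, Amer. Math. Soc. Transl. Ser. 2, 212 (2004), 237--258.

\bibitem{MMS89} R. S. MacKay, J. D. Meiss, J. Stark, Converse KAM theory for symplectic twist maps, Nonlinearity 2 (1989), 555--570.

\bibitem{PP15} C. Procesi, M. Procesi, A KAM algorithm for the resonant non-linear Schr\"odinger equation, Adv. Math. 272 (2015), 399--470.

\bibitem{TL26} Z. Tong, Y. Li, Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations, arXiv:2610.22072.

\bibitem{ZS72} V. E. Zakharov, A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Soviet Phys. JETP 34 (1972), 62--69.

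\end{thebibliography}
\end{document}
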